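\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}

\begin{document}

\title{Intersection multiplicities with modules of dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a formally equidimensional local ring of dimension at least four, and let $G_\bullet$ be a bounded free complex with homology of finite length. We prove that $\chi(G_\bullet\otimes N)=0$ for every finitely generated module $N$ of dimension at most two. The ring may have mixed characteristic and arbitrary singularities. This settles the two-dimensional case of a conjecture of Dao and Kurano. It follows that Dutta multiplicity equals Euler characteristic over every Gorenstein ring of dimension four, and that Serre's vanishing conjecture holds for pairs of modules of finite projective dimension over every Gorenstein ring of dimension six.
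\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring of dimension $d$, and let $G_\bullet$ be a bounded complex of finitely generated free modules whose homology has finite length. For a finitely generated module $N$, put
$$
\chi(G_\bullet\otimes N)=\sum_i(-1)^i\ell\bigl(H_i(G_\bullet\otimes_RN)\bigr).
$$
If $R$ is regular, this number is zero whenever $\dim N<d$. Over singular rings it need not be. Dutta, Hochster and McLaughlin \cite{DHM} found a nonzero value with $d=3$ and $\dim N=2$, and Miller and Singh \cite{MS} found one with $d=5$ and $\dim N=3$.

Dao and Kurano \cite{DK} conjectured that over a domain the number vanishes whenever $\dim N\le d/2$. For $\dim N=1$ this is a theorem of Foxby \cite{Fo} and Roberts \cite{RobMacRae}. For the cone over a smooth projective variety, Roberts and Srinivas \cite{RS} and Kurano \cite{Ku} related the question to Lefschetz theorems on that variety. Our aim is to prove the case $\dim N=2$ for all rings.

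\begin{theorem}\label{main}
Let $R$ be a Noetherian local ring such that $\dim\widehat R/\mathfrak q\ge4$ for every minimal prime $\mathfrak q$ of $\widehat R$. Let $G_\bullet$ be a bounded complex of finitely generated free $R$-modules with homology of finite length. Then
$$
\chi(G_\bullet\otimes N)=0
$$
for every finitely generated $R$-module $N$ with $\dim N\le2$.
\end{theorem}

By \cite{DHM}, four cannot be replaced by three. The theorem reduces at once to $d=4$, where $N$ has exactly half the dimension of $R$. The essential difficulty is a ring of mixed characteristic whose singularity is not isolated. There the theory of weights and the decomposition theorem are not available, and the fiber of an alteration over the closed point need not support an anti-ample divisor. We work instead on a semistable degeneration of threefolds, and the only positivity theorem we use is the Hodge index theorem for divisors. We do not prove the conjecture of Dao and Kurano for $\dim N\ge3$.

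There are two applications to Gorenstein rings. In characteristic $p$, let $F$ denote the Frobenius functor. Szpiro \cite{Sz} conjectured that
$$
\ell(F^n(M))=p^{nd}\,\ell(M)
$$
for modules $M$ of finite length and finite projective dimension. Over Gorenstein rings this is true for $d\le3$ by Dutta \cite{Du}, and false for $d=5$ by \cite{MS}. We prove it for $d=4$, along with its counterpart in mixed characteristic.

The second application concerns Serre's vanishing conjecture for two modules that both have finite projective dimension. Roberts \cite{RobVan} and Gillet and Soul\'e \cite{GS} proved it over complete intersections. We prove it over all Gorenstein rings of dimension at most six.

\section{Background}\label{background}

Complexes of free modules are bounded and have finitely generated terms. Chow groups $A_i(-)$ have rational coefficients and are indexed by Krull dimension. We use intersection theory over a regular base, as in \cite[\S20.1]{Fu}.

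Let $G_\bullet$ be a complex of vector bundles on $X$ that is exact off a closed set $T$. For every $X'\to X$, with $T'$ the inverse image of $T$, there are local Chern characters
$$
\ch_i(G_\bullet)\colon A_j(X')\longrightarrow A_{j-i}(T').
$$
It is enough that $G_\bullet$ be defined on a neighborhood of $T$, since cycles can first be restricted to that neighborhood. We use the following facts from \cite[Chapter 18]{Fu} and \cite{RobBook}.

\begin{enumerate}
\item[(C1)] The operators $\ch_i(G_\bullet)$ commute with proper push-forward, with Chern classes of vector bundles, and with intersection by Cartier divisors. They are additive on direct sums of complexes.
\item[(C2)] Let $R$ be a quotient of a regular local ring. A finitely generated module $N$ has Todd classes $\tau_i(N)\in A_i(\Supp N)$, of which the top one is the cycle of $N$. If $G_\bullet\otimes N$ has homology of finite length, then
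$$
\chi(G_\bullet\otimes N)=\sum_i\ch_i(G_\bullet)(\tau_i(N)).
$$
\item[(C3)] If $a$ is a nonzero function on an integral scheme $X$, and $G_\bullet$ is a shift of $\mathcal O_X\xrightarrow{a}\mathcal O_X$, then $\ch_2(G_\bullet)([X])=0$.
\item[(C4)] If $Y$ is regular and projective over a discrete valuation ring, every element of $A_*(Y)$ is obtained by applying to $[Y]$ a polynomial in Chern classes of vector bundles. This follows from the Riemann--Roch isomorphism.
\end{enumerate}

The theorem of Foxby and Roberts is used in the following form; see \cite{Fo} and \cite[Theorem 3]{RobMacRae}.

\begin{theorem}\label{foxby}
Let $R$ be an equidimensional quotient of a regular local ring, and let $i\in\{0,1\}$. Let $G_\bullet$ be a free complex whose support has codimension greater than $i$. Then $\ch_i(G_\bullet)$ vanishes on $A_i(Z)$ for each closed set $Z$ that meets this support only in the closed point.
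\end{theorem}

For a smooth projective variety $W$ over an algebraically closed field, $N^1(W)$ denotes the space of $\Q$-divisors modulo numerical equivalence. Let $r=\dim W\ge2$ and let $A$ be ample. The Hodge index theorem says that if $D\in N^1(W)$ and $A^{r-1}D=0$, then $A^{r-2}D^2\le0$, with equality only for $D=0$.

Let $V$ be a complete discrete valuation ring with algebraically closed residue field. By a \emph{semistable scheme} over $V$ we mean a regular integral scheme, projective and flat over $V$, with the following two properties. Its generic fiber is smooth and geometrically irreducible. Its special fiber is a reduced divisor with simple normal crossings. The special fiber is then connected.

By de Jong \cite[Theorem 6.5]{dJ}, every integral scheme that is projective and flat over $V$ is the image, under a generically finite morphism, of a semistable scheme over a finite extension of $V$. We call this a \emph{semistable alteration}.

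Finally, we need Eisenbud's theorem on perturbations of complexes \cite{Ei}.

\begin{theorem}\label{perturb}
Let $K_\bullet$ be a free complex over a Noetherian local ring $(\Lambda,\n)$. There is an integer $t$ with the following property. Let $K'_\bullet$ be a complex with the same terms, whose differential is congruent to that of $K_\bullet$ modulo $\n^t$. Then $H_i(K'_\bullet)=0$ whenever $H_i(K_\bullet)=0$. If all the homology of $K_\bullet$ has finite length, then $\ell(H_i(K'_\bullet))=\ell(H_i(K_\bullet))$ for every $i$.
\end{theorem}

\section{Overview of the proof}\label{overview}

We deduce Theorem~\ref{main} from a geometric statement.

\begin{theorem}\label{geom}
Let $V$ be a complete discrete valuation ring with algebraically closed residue field. Let $X$ be an integral scheme of dimension four, projective and flat over $V$. Let $G_\bullet$ be a free complex, defined near a closed point $x$ and exact away from $x$. Then $\ch_2(G_\bullet)$ vanishes on $A_2(X)$.
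\end{theorem}

To prove this we take a semistable alteration $Y\to X$ and study the class $c=\ch_2(G_\bullet)([Y])$. It is a sum of divisors on the components of the special fiber. Section~\ref{degen} provides two index theorems for such sums. In Section~\ref{chern} we use the first to show that the divisors can be chosen to agree numerically wherever two components meet. They then behave like a single divisor class on the generic fiber, and the second index theorem shows that this class is zero.

Here we carry out the reduction, following the approximation method of Peskine and Szpiro \cite{PS}.

\begin{proof}[Proof that Theorem~\ref{geom} implies Theorem~\ref{main}]
Suppose that $\chi(G_\bullet\otimes N)\neq0$. We may take $R$ complete and, by additivity, $N=R/\mathfrak p$ with $\mathfrak p$ prime. As $R$ is catenary, $\mathfrak p$ contains a prime $\mathfrak q$ with $\dim R/\mathfrak q=4$. Replace $R$ by $R/\mathfrak q$.

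By Cohen's theorem, $R$ is now finite and torsion-free over $\Lambda=V[[x_1,x_2,x_3]]$, where $V$ is a complete discrete valuation ring with the same residue field as $R$. Extend $V$, keeping its uniformizer, so that the residue field becomes algebraically closed, and make the corresponding base change of $\Lambda$. Lengths are unchanged, and $R$ remains local, finite and torsion-free over $\Lambda$. Let $\n$ be the maximal ideal of $\Lambda$. Choose the following data.
\begin{enumerate}
\item Finite free $\Lambda$-resolutions $L_\bullet$ of $R$ and $P_\bullet$ of $N$, and a $\Lambda$-linear injection $R\to\Lambda^s$.
\item A system of parameters $f_1,\dots,f_4$ of $\Lambda$ such that $f_1$ and $f_2$ annihilate $N$, together with null-homotopies for all the $f_i$ on $G_\bullet$.
\item A filtered free $\Lambda$-complex $K_\bullet$ with a map to $G_\bullet\otimes N$, whose $i$th graded piece is a sum of $\operatorname{rank}G_i$ shifted copies of the augmentation $P_\bullet\to N$. It is obtained by successive mapping cones.
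\end{enumerate}

Let $\Lambda^h\subset\Lambda$ be the henselization of $V[x_1,x_2,x_3]$ at the origin of the special fiber. The algebra $R$, the module $N$, the complex $G_\bullet$ and the data above are defined over a finitely generated $\Lambda^h$-subalgebra $T$ of $\Lambda$. Over $T$ we require the identities among the maps and the presentations $R=H_0(L_\bullet)$ and $N=H_0(P_\bullet)$, but no other exactness. By Artin's theorem \cite[Theorem 1.10]{Ar}, for every $t$ there is a $\Lambda^h$-algebra map $T\to\Lambda^h$ that agrees with the inclusion modulo $\n^t$. Take $t$ large, and indicate base change along this map by a prime.

Apply Theorem~\ref{perturb} to the complexes $L_\bullet\to\Lambda^s$, $P_\bullet$ and $K_\bullet$. It shows that $R'$ embeds in a free $\Lambda^h$-module, that $P'_\bullet$ resolves $N'$, and hence that
$$
\chi(G'_\bullet\otimes N')=\chi(K'_\bullet)=\chi(K_\bullet)\ne0.
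$$
The ring $R'$ is local, since its closed fiber is that of $R$. The elements $f'_i$ are still a system of parameters. Thus $\dim N'\le2$, and $G'_\bullet$ has homology of finite length.

Using additivity again, replace $N'$ by $R'/\mathfrak p'$ for a prime $\mathfrak p'$, and replace $R'$ by its quotient by a minimal prime contained in $\mathfrak p'$. This quotient is a domain, finite and torsion-free over $\Lambda^h$. Now descend to a local \'etale neighborhood of the origin, which changes neither lengths nor dimensions, and take a projective closure.

We obtain a counterexample with $R=\mathcal O_{X,x}$, where $X$ and $x$ are as in Theorem~\ref{geom}. For this ring, (C2) and Theorems~\ref{foxby} and~\ref{geom} give $\chi(G_\bullet\otimes N)=0$, a contradiction.
\end{proof}

\section{Degenerations of surfaces and threefolds}\label{degen}

Let $Y$ be a semistable scheme of relative dimension $r\in\{2,3\}$, with an ample line bundle $A$. Write its special fiber as $Y_0=Y_1+\dots+Y_n$, and put $Y_{jk}=Y_j\cap Y_k$ for $j\ne k$. Set
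$$
B=\bigoplus_{j=1}^nN^1(Y_j).
$$
An element $c=(c_j)$ of $B$ is represented by a cycle $\sum c_j$ of dimension $r-1$ on $Y_0$.

Call $D\in B$ \emph{compatible} if $D_j$ and $D_k$ are numerically equivalent on $Y_{jk}$ for all $j\ne k$. Such an element has a well-defined numerical class on every integral closed subscheme of $Y_0$. A product of $m$ compatible elements therefore has a degree on $A_m(Y_0)$. A line bundle on $Y$ gives a compatible element, which we denote by the same letter. We write $(D^{(1)}\cdots D^{(r)})$ for the degree of a product on $[Y_0]$. For line bundles this is the intersection number on the generic fiber.

A \emph{vertical divisor} is a sum $v=\sum v_jY_j$ with $v_j\in\Q$. Since $Y_0$ is principal, the compatible element $\bar v$ defined by $v$ has components
$$
\bar v_j=\sum_{k\ne j}(v_k-v_j)Y_{jk}.
$$
The sum of these cycles over $j$ is zero. If $M$ is a product of $r-1$ line bundles, then
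\begin{equation}\label{laplace}
M\cdot v^2=-\sum_{j<k}(v_j-v_k)^2\,(M\cdot Y_{jk}).
\end{equation}
This form is negative semidefinite when the line bundles are nef. For $M=A^{r-1}$ its radical is $\Q Y_0$, because $Y_0$ is connected. Consequently, for $c\in B$,
\begin{equation}\label{adjust}
\sum_jA^{r-1}c_j=0\quad\Longrightarrow\quad
\text{there is $v$ with $A^{r-1}(c_j-\bar v_j)=0$ for all $j$.}
\end{equation}

\begin{lemma}\label{index1}
Let $h$ be a nef line bundle on $Y$ with $(hA^{r-1})>0$. Let $D$ be a compatible element with $(DhA^{r-2})=0$. Then $(D^2A^{r-2})\le0$. If equality holds and $(h^2A^{r-2})>0$, then $D=\bar v$ for a vertical divisor $v$.
\end{lemma}

\begin{proof}
Consider the form $\langle D,D'\rangle=(DD'A^{r-2})$ on compatible elements. Every $\bar v$ lies in its radical. Suppose that $\langle D',A\rangle=0$, and choose $v$ for $D'$ as in \eqref{adjust}. The Hodge index theorem on the components gives
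$$
\langle D',D'\rangle=\sum_jA^{r-2}(D'_j-\bar v_j)^2\le0,
$$
with equality only if $D'=\bar v$. Modulo the elements $\bar v$, the form is therefore nondegenerate and has exactly one positive direction.

The image of $h$ in this quotient is nonzero and has nonnegative square. Its orthogonal complement is thus negative semidefinite, and is negative definite if the square is positive.
\end{proof}

For the rest of this section let $r=3$. For $c,c'\in B$, intersect a cycle representing $c$ with the Cartier divisor $Y_k$, and take the degree of $c'_k$ on the result. Summing over $k$ gives
\begin{equation}\label{q}
q(c,c')=\sum_kc'_k\cdot(Y_k\cdot c)=-\sum_{j<k}(c_j-c_k)(c'_j-c'_k)\cdot Y_{jk}.
\end{equation}
The second equality follows from $Y_k|_{Y_k}=-\sum_{j\ne k}Y_{jk}$. Thus $q$ is a symmetric bilinear form on $B$, and compatible elements lie in its radical.

Let $\Gamma\subset B$ be spanned by the elements that have $[S]$ in position $j$, $-[S]$ in position $k$, and zero elsewhere, where $S$ runs over the components of the $Y_{jk}$. These are represented by the zero cycle, so $\Gamma$ also lies in the radical of $q$. Note that $\bar v\in\Gamma$.

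For a line bundle $M$ and a vertical divisor $v$, let $Mv\in B$ have components $v_jM|_{Y_j}$. Then $q(Mv,M'v')=MM'\cdot v\cdot v'$.

The next proposition is the threefold case, in numerical form, of the index theorem for cycles on a degenerate fiber studied by Bloch, Gillet and Soul\'e \cite{BGS} and K\"unnemann \cite{Kun}. We give a direct proof. It uses the Hodge index theorem much as Rapoport and Zink \cite{RZ} did for surfaces.

\begin{proposition}\label{index2}
Let $c\in B$ satisfy $q(c,Av)=0$ for all vertical divisors $v$. Then $q(c,c)\ge0$. If $q(c,c)=0$, then $c$ is congruent modulo $\Gamma$ to a compatible element.
\end{proposition}

\begin{proof}
Define a second form on $B$ by $b(c,c')=\sum_jA\,c_j\,c'_j$. We first show that $b$ is negative semidefinite on $\Gamma$.

Write $g\in\Gamma$ as $g_j=\sum_Sa_{S,j}[S]$, where $a_{S,j}=-a_{S,k}$ for a component $S$ of $Y_{jk}$. The normal bundles of $S$ in $Y_j$ and $Y_k$ have sum $-\sum_{l\ne j,k}Y_l|_S$. Hence $b(g,g)$ is a sum of contributions from the components $C$ of the triple intersections $Y_j\cap Y_k\cap Y_l$.

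Fix such a curve $C$. Let $S\subset Y_{jk}$, $S'\subset Y_{kl}$ and $S''\subset Y_{lj}$ be the components containing it, and put $\alpha=a_{S,j}$, $\beta=a_{S',k}$ and $\gamma=a_{S'',l}$. The self-intersections contribute $-(\alpha^2+\beta^2+\gamma^2)(A\cdot C)$, and the cross terms contribute $-2(\alpha\beta+\beta\gamma+\gamma\alpha)(A\cdot C)$. The total is
$$
-(\alpha+\beta+\gamma)^2(A\cdot C)\le0.
$$

Next we identify the radical of $b|_\Gamma$. An element $c'\in B$ satisfies $b(c',\Gamma)=0$ exactly when
\begin{equation}\label{primitive}
A\cdot(c'_j-c'_k)\cdot S=0\qquad\text{for every component $S$ of every $Y_{jk}$.}
\end{equation}
So each $\bar v$ lies in this radical. Conversely, let $g$ lie in it. We have $\sum_jA^2g_j=0$ because $g\in\Gamma$, so we may choose $v$ for $g$ as in \eqref{adjust}. Then
$$
0=b(g-\bar v,g-\bar v)=\sum_jA\,(g_j-\bar v_j)^2,
$$
and the Hodge index theorem on the threefolds $Y_j$ gives $g=\bar v$.

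Now $b(c,\bar v)=q(c,Av)=0$. The functional $b(c,-)$ therefore vanishes on the radical of $b|_\Gamma$, so there is $c'\in c+\Gamma$ with $b(c',\Gamma)=0$. By \eqref{q},
$$
q(c,c)=q(c',c')=-\sum_{j<k}(c'_j-c'_k)^2\cdot Y_{jk}.
$$
By \eqref{primitive} and the Hodge index theorem on the surfaces $S$, this number is nonnegative, and it is zero only if $c'$ is compatible.
\end{proof}

\begin{corollary}\label{negindex}
A subspace of $B$ on which $q$ is negative definite has dimension at most $n-1$.
\end{corollary}

\begin{proof}
The element $AY_0$ is compatible, so the equations $q(c,Av)=0$ define a subspace of codimension at most $n-1$. The form $q$ is nonnegative on that subspace.
\end{proof}

\section{The second local Chern character}\label{chern}

We now prove Theorem~\ref{geom}. Let $\pi\colon Y\to X$ be a semistable alteration, and use the notation of Section~\ref{degen} with $r=3$. Let $h$ be the pull-back of a very ample line bundle on $X$. Put $E=\pi^{-1}(x)\subset Y_0$, abbreviate $\ch_2(G_\bullet)$ to $\ch_2$, and set
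$$
c=\ch_2([Y])\in A_2(E).
$$
Represent $c$ by a cycle on $E$, and assign each of its components to some $Y_j$ containing it. This gives an element of $B$, which we also call $c$.

For a divisor $\sigma$ on $Y_k$, property (C1) gives
\begin{equation}\label{projection}
q(c,\sigma)=\deg\ch_2(\sigma)=\ch_2(\pi_*\sigma).
\end{equation}
This is zero if $\pi$ maps the support of $\sigma$ to a set of dimension at most one. In particular,
\begin{equation}\label{isotropic}
q(c,c)=0.
\end{equation}
Since $h$ is trivial on $E$, we also have
\begin{equation}\label{hc}
h\cdot c=0\quad\text{in }A_1(Y_0).
\end{equation}

Let $I$ be the set of indices $j$ with $\dim\pi(Y_j)\ge2$, and let $J$ be its complement. The set $I$ is nonempty, since $Y_0$ maps onto the special fiber of $X$.

\begin{lemma}\label{connected}
Join $j,k\in I$ by an edge if $h^2\cdot Y_{jk}>0$. The resulting graph is connected.
\end{lemma}

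\begin{proof}
Let $C\subset Y$ be the inverse image of a linear subspace of codimension two that is general on both fibers. Such a subspace exists, because the integral points of the parameter space that reduce into a given nonempty open set are Zariski dense in its generic fiber.

The two equations of $C$ form a regular sequence on $Y_0$, so $C$ is flat over the base. Its generic fiber is irreducible by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, since the generic fiber of $Y$ has an image of dimension three. Hence $C$ is connected. As the base is complete and $C$ is proper, its special fiber $C_0$ is connected as well.

By generality, $C_0$ meets $Y_j$ exactly when $j\in I$. It meets $Y_{jk}$ exactly when $\dim\pi(Y_{jk})=2$, that is, when $h^2\cdot Y_{jk}>0$. The lemma follows.
\end{proof}

\begin{lemma}\label{step1}
The element $c$ is congruent modulo $\Gamma$ to a compatible element $D$.
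\end{lemma}

\begin{proof}
Fix $j_0\in I$. Let $u$ range over vertical divisors with indices in $I\setminus\{j_0\}$, and let $w$ range over those with indices in $J$. By \eqref{laplace} and Lemma~\ref{connected}, the form $h^2u^2$ is negative definite. The form $A^2w^2$ is negative definite because $j_0\notin J$.

For a rational number $\varepsilon>0$, define
$$
\varphi(u,w)=h(u+w)+\varepsilon Aw\in B.
$$
By \eqref{hc} and \eqref{projection}, every $\varphi(u,w)$ is $q$-orthogonal to $c$.

The class $h^2$ is numerically trivial on $Y_j$ for $j\in J$. Writing $\varphi$ for $\varphi(u,w)$, we obtain
\begin{align*}
q(\varphi,\varphi)
&=h^2u^2+2\varepsilon\,hA\,(uw+w^2)+\varepsilon^2A^2w^2\\
&\le h^2u^2-\tfrac{\varepsilon}{2}\,hA\,u^2+\varepsilon^2A^2w^2.
\end{align*}
The inequality holds because $hA\,(w+u/2)^2\le0$ by \eqref{laplace}. For small $\varepsilon$, the last expression is negative definite in $(u,w)$.

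The image $\mathcal N$ of $\varphi$ is then a negative definite subspace of dimension $n-1$. We have $B=\mathcal N\oplus\mathcal N^\perp$, and Corollary~\ref{negindex} shows that $q$ is positive semidefinite on $\mathcal N^\perp$. Since $c\in\mathcal N^\perp$, equation \eqref{isotropic} places $c$ in the radical of $q$. Now apply Proposition~\ref{index2}.
\end{proof}

Elements of $\Gamma$ are represented by the zero cycle. Hence, for compatible $D'$ and $D''$,
\begin{equation}\label{transfer}
(DD'D'')=D'D''\cdot c.
\end{equation}
In particular, \eqref{hc} shows that $(DhD')=0$ for every compatible $D'$.

\begin{lemma}\label{step2}
For every prime divisor $W$ on $Y$ we have $(D^2W)\le0$.
\end{lemma}

\begin{proof}
If $W$ is vertical, then $W\cdot[Y_0]=0$ and $(D^2W)=0$. Suppose then that $W$ is flat over the base, so that $W\cdot[Y_0]$ is the cycle of its special fiber.

First assume that $\dim\pi(W)\ge2$. Let $W'\to W$ be a semistable alteration; it has relative dimension two. The element $D$ pulls back to a compatible element on $W'$. The special fiber of $W'$ pushes forward to a positive multiple of $W\cdot[Y_0]$, so $(Dh)=0$ on $W'$. The bundle $h$ is globally generated and defines a nonconstant map on the generic fiber of $W'$, so its product with an ample class is positive. Lemma~\ref{index1}, with $r=2$, gives $(D^2)\le0$ on $W'$. Therefore $(D^2W)\le0$.

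Now assume that $\dim\pi(W)=1$. By \eqref{transfer} and (C1),
$$
(D^2W)=D\cdot(W\cdot c)=D\cdot\ch_2([W]).
$$
We show that $\ch_2([W])=0$. This is clear if $x\notin\pi(W)$. Otherwise $\pi(W)$ is finite over $V$ with closed point $x$, and its normalization is the spectrum of a discrete valuation ring $V'$. Over $V'$, the complex $G_\bullet$ has torsion homology, and so is a direct sum of shifts of complexes $V'\xrightarrow{a}V'$ with $a\ne0$. The normalization of $W$ dominates $\operatorname{Spec}V'$, and $\ch_2$ vanishes on its fundamental class by (C3). Pushing forward gives $\ch_2([W])=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
Since $\pi$ is generically finite, $\pi_*(A^{-1})\ne0$. Some ample twist of this sheaf has a nonzero section. Hence $mh$ is linearly equivalent to $A+W$, for some integer $m$ and some effective divisor $W$. Lemma~\ref{step2} and the equation $(D^2h)=0$ give
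$$
(D^2A)=-(D^2W)\ge0.
$$
On the other hand, $(DhA)=0$, while $(hA^2)$ and $(h^2A)$ are positive. Lemma~\ref{index1}, with $r=3$, shows that $D=\bar v$ for a vertical divisor $v$. Thus $c\in\Gamma$.

Let $z\in A_2(X)$. As $\pi$ is proper and surjective, $z=\pi_*z'$ for some $z'\in A_2(Y)$. By (C4), $z'=\theta\cap[Y]$, where $\theta$ is a polynomial of weighted degree two in Chern classes of vector bundles. By (C1),
$$
\ch_2(z)=\deg\ch_2(z')=\deg(\theta\cap c)=\sum_j\theta|_{Y_j}\cdot c_j.
$$
The last sum depends only on the numerical classes of the $c_j$, so it defines a linear functional on $B$. This functional vanishes on each generator of $\Gamma$. Therefore $\ch_2(z)=0$.
\end{proof}

\section{Further consequences of the theorem}\label{further}

The support of the complex need not be a point.

\begin{corollary}\label{relative}
Let $R$ be an equidimensional quotient of a regular local ring, of dimension $d$. Let $G_\bullet$ be a free complex whose support has dimension at most $d-4$, and let $Z$ be a closed set that meets this support only in the closed point. Then $\chi(G_\bullet\otimes N)=0$ for all finitely generated $N$ supported in $Z$ with $\dim N\le2$. Moreover, $\ch_2(G_\bullet)$ vanishes on $A_2(Z)$.
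\end{corollary}

\begin{proof}
By prime avoidance there are $s\le d-4$ elements $y_1,\dots,y_s\in\m$ that annihilate $N$ and cut the support of $G_\bullet$ down to the closed point. The ring $\widehat R$ is equidimensional and catenary, so every component of $\widehat R/(y)$ has dimension at least four. Theorem~\ref{main}, applied over $R/(y)$, gives the first assertion. The second follows from the first by (C2) and Theorem~\ref{foxby}.
\end{proof}

Let $R$ be complete of dimension $d$, and let $G_\bullet$ have homology of finite length. Its \emph{Dutta multiplicity} is defined in every characteristic by
$$
\chi_\infty(G_\bullet)=\ch_d(G_\bullet)(\tau_d(R)).
$$
For a ring that is not complete, one passes to the completion. We use the following further facts from \cite{RobBook}. Dualizing a complex multiplies $\ch_i$ by $(-1)^i$. If $R$ is Gorenstein, then $\tau_{d-1}(R)=0$. If $R$ is complete of characteristic $p$ with perfect residue field, then
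$$
\chi(F^n(G_\bullet))=\sum_ip^{ni}\ch_i(G_\bullet)(\tau_i(R)).
$$

\begin{theorem}\label{four}
Let $R$ be a formally equidimensional local ring of dimension four, and let $G_\bullet$ be a free complex with homology of finite length. Then
$$
2\chi_\infty(G_\bullet)=\chi(G_\bullet)+\chi(\operatorname{Hom}_R(G_\bullet,R)).
$$
If $R$ is Gorenstein, then $\chi_\infty(G_\bullet)=\chi(G_\bullet)$. If in addition $R$ has characteristic $p$, then
$$
\ell(F^n(M))=p^{4n}\ell(M)
$$
for all $n\ge0$ and all modules $M$ of finite length and finite projective dimension.
\end{theorem}

\begin{proof}
We may assume that $R$ is complete. By Theorem~\ref{foxby} and Corollary~\ref{relative}, formula (C2) becomes
$$
\chi(G_\bullet)=\chi_\infty(G_\bullet)+\ch_3(G_\bullet)(\tau_3(R)).
$$
The last term changes sign on dualizing, and it is zero when $R$ is Gorenstein. This proves the first two assertions.

For the third, make the residue field perfect by a flat local extension whose closed fiber is a field. Then apply the formula for $\chi(F^n(G_\bullet))$ to a resolution of $M$, which stays acyclic under Frobenius by \cite{PS}.
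\end{proof}

In Kurano's terminology \cite{Ku}, complete Gorenstein local rings of dimension four are thus numerically Roberts. It also follows that the Gorenstein example of \cite{MS} has the least possible dimension.

\begin{theorem}\label{six}
Let $R$ be a Gorenstein local ring of dimension $d\le6$. Let $M$ and $N$ be finitely generated modules of finite projective dimension such that $M\otimes N$ has finite length and $\dim M+\dim N<d$. Then
$$
\sum_i(-1)^i\ell(\Tor_i^R(M,N))=0.
$$
\end{theorem}

\begin{proof}
We may assume that $R$ is complete. Let $G_\bullet$ and $G'_\bullet$ be finite free resolutions of $M$ and $N$. Local Chern characters are multiplicative and commute with one another \cite{RobVan}, so the alternating sum equals
$$
\sum_{i,j}\ch_i(G_\bullet)\ch_j(G'_\bullet)(\tau_{i+j}(R)).
$$
Suppose that the term with index $(i,j)$ is nonzero. The class $\ch_j(G'_\bullet)(\tau_{i+j}(R))$ lies in $A_i(\Supp N)$, so $i\le\dim N$. By symmetry, $j\le\dim M$. Hence $i+j<d$, and since $\tau_{d-1}(R)=0$ we have $i+j\le d-2\le4$.

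The support of $M$ has codimension greater than $\dim N\ge i$. Theorem~\ref{foxby} therefore forces $i\ge2$, and likewise $j\ge2$. So $i=j=2$ and $d=6$.

Both modules now have dimension at least two, and the sum of their dimensions is at most five. One of them, say $M$, thus has dimension $2=d-4$. By Corollary~\ref{relative}, $\ch_2(G_\bullet)$ vanishes on $A_2(\Supp N)$, a contradiction.
\end{proof}

\end{document}
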